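\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\E{{\mathbb E}}
\def\T{{\mathcal T}}
\def\F{{\mathcal F}}
\def\cE{{\mathcal E}}
\def\cL{{\mathcal L}}
\def\one{{\mathbf 1}}
\def\eps{{\varepsilon}}
\def\Var{\operatorname{Var}}
\def\Err{\mathrm{Err}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\title{Unit-area triangles in the plane: Incidences and heights}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $n$ points in the plane span $O(n^{13/6-c})$ triangles of unit area, for an absolute constant $c>0$. This improves the bound $O(n^{20/9})$ of Raz and Sharir~\cite{RS}. Incidence geometry brings the exponent down to $13/6$, and an arithmetic argument, based on the product formula, takes it below that value. We also treat two special cases. (i) If the coordinates are algebraic numbers, of any degree, with logarithmic height at most $k^c$, then a family of unit-area triangles that uses no side more than $k$ times has $O(n^2k^{1-c})$ members. (ii) If the coordinates are fractions with numerators and denominators of size $n^{O(1)}$, then no nonzero area occurs more than $n^{2+o(1)}$ times, and the exponent $2$ is best possible.
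\end{abstract}

\section{Introduction}

How often can the same positive area occur among the triangles spanned by $n$ points in the plane? The question goes back to Oppenheim in 1967, and after scaling it is a question about triangles of unit area. Erd\H{o}s and Purdy~\cite{EP} found a piece of the integer lattice with $\Omega(n^2\log\log n)$ triangles of equal area, and proved the upper bound $O(n^{5/2})$. The exponent was lowered to $7/3$ by Pach and Sharir~\cite{PS}, to $44/19$ by Dumitrescu, Sharir and T\'oth~\cite{DST}, and to $9/4+\eps$ by Apfelbaum and Sharir~\cite{AS}. The best published bound, $O(n^{20/9})$, is due to Raz and Sharir~\cite{RS}.

We prove the bound $O(n^{13/6-c})$, for an absolute constant $c>0$. The constant is effective but very small, and we do not compute it. The truth is expected to be nearly quadratic, and for general point sets this remains open.

The proof has two stages. The first combines known tools. We count the quadruples of~\cite{RS} using the proximity method of Solymosi and Zahl~\cite{SZ}. This gives the bound $O(n^{13/6+\eps})$, and it describes the sets that come close to it. In such a set, $n^{2-o(1)}$ pairs are sides of about $n^{1/6}$ triangles each, and the lines that carry the third vertices nearly attain the Szemer\'edi--Trotter bound.

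The second stage, which is our main contribution, shows that these sets do not exist. In the integer lattice, a line parallel to a side $qr$ is rich only when $q-r$ is short or is divisible by a large integer, that is, when $q$ and $r$ are close in some absolute value. The product formula turns this remark into an identity, valid over any number field. Summed over all places and averaged over the triangles, two apexes over a common side are as close to each other as the two ends of a side. We show that when $n^{2-o(1)}$ pairs are sides, the apexes are strictly closer, up to an error that is a small multiple of the height of the points. We then use a theorem of Guth and Katz~\cite{GK} to show that the height is too small for this error to matter.

The use of the product formula to pass a Szemer\'edi--Trotter threshold comes from OpenAI's recent work on unit and pinned distances~\cite{OAI1,OAI2}, and from Solymosi's account and refinement of it~\cite{So}. From there we take the specialization to a number field, the choice of an expanding subconfiguration by maximization, and the representation of logarithmic distances by cells. Those proofs rely on the factorization of the squared distance into two linear forms. The area has no such factorization, and our local inequality and height bound are proved by different means.

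We end with two variations. The first concerns points with algebraic coordinates of moderate height and arbitrary degree, the kind of set that was used to disprove the unit distance conjecture~\cite{ABG,Saw}. For these the arithmetic argument applies to every exponent above $2$. The second concerns rational points of polynomial size, for which we obtain the sharp exponent $2$.

\section{Unit-area triangles in the plane}\label{sec:main}

\begin{theorem}\label{main1}
There is an absolute constant $c>0$ such that any $n$ points in the plane span $O(n^{13/6-c})$ unit-area triangles.
\end{theorem}

We use the following theorem throughout.

\begin{theorem}[{\bf Szemer\'edi and Trotter~\cite{ST}}]\label{ST}
Any $M$ points and $N$ lines in $\R^2$ have $O(M^{2/3}N^{2/3}+M+N)$ incidences. For $k\ge2$, there are $O(M^2/k^3+M/k)$ lines that contain at least $k$ of the points.
\end{theorem}

We identify a point $(x_1,x_2)$ with the vector $(x_1,x_2,1)$, and a nonzero covector with the line on which it vanishes. Let $\omega$ be the covector $x\mapsto x_3$, let $x\times y=\det(x,y,\cdot)$, and define the bilinear map
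$$
\ell(x,y)=x\times y-\omega(x)\omega(y)\,\omega .
$$
After halving one coordinate, a unit-area triangle becomes a cyclically ordered triple $(p,q,r)$ with $\det(p,q,r)=1$. From now on, \emph{triangle} means such a triple. Its \emph{edges} are $(p,q),(q,r),(r,p)$, and its \emph{lines} are $\ell_p=\ell(q,r)$, $\ell_q=\ell(r,p)$ and $\ell_r=\ell(p,q)$. We have
\begin{equation}\label{eq:ell}
\ell_p(p)=0,\qquad \ell_p(q)=\ell_p(r)=-1 .
\end{equation}
The line $\ell(q,r)$ is the locus of all possible apexes over the edge $(q,r)$.

\medskip
\noindent{\bf Proof of Theorem~\ref{main1}.}
Fix a small $\delta>0$. Suppose that $n$ is large and that an $n$-point set $S$ spans at least $n^{13/6-\delta}$ triangles. The letter $K$ denotes a factor of the form $n^{O(\delta)}$, which may change from one occurrence to the next. By Tarski's transfer principle, we may assume that the coordinates lie in a number field $F\subset\R$.

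The lines with more than $n^{1/2}$ points have $O(n)$ incidences with $S$. Given such a line, a vertex on it and a vertex off it, there are $O(1)$ triangles that have a side along this line or have it as one of their lines. We discard these $O(n^2)$ triangles.

Group the remaining edges $(q,r)$ by the powers of two $m,k\le n^{1/2}$ for which the line through $q$ and $r$ has between $m$ and $2m$ points, and $\ell(q,r)$ has between $k$ and $2k$ points. Split each group by the power of two $w$ for which the line $\ell(q,r)$ is shared by between $w$ and $2w$ edges of the group. This gives $O(\log^3n)$ classes.

\begin{prop}\label{prop:count}
A class with $E$ edges satisfies $Ew=O(n^{5/2+\eps})$, for every $\eps>0$.
\end{prop}

Theorem~\ref{ST} gives $E=O(wn^2/k^3)$, and hence $E^2k^3=O(n^{9/2+\delta})$. The edges of a class lie in at most $2Ek$ triangles, so we may discard the triangles that have an edge in a class with $Ek<n^{13/6-2\delta}$. In every other class we get, using $E\le n^2$,
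$$
n^{1/6}/K\le k\le Kn^{1/6},\qquad E\ge n^2/K,\qquad w\le Kn^{1/2}.
$$
We are left with at least $n^{13/6}/K$ triangles, which have the following property.
\begin{equation}\label{eq:tight}
\parbox{0.82\textwidth}{They have at most $Kn^{3/2}$ lines in all. Each of these lines contains at most $Kn^{1/6}$ points, and belongs to at most $Kn^{1/2}$ edges.}
\end{equation}

For a family $\T$ of triangles, let $(p,q,r)$ be a uniformly random member, with a uniformly random first vertex, and let $\mu$ be the common law of $p,q,r$. Call $\T$ \emph{$(k,M)$-regular} if
\begin{itemize}
\item[(R1)] every edge of $\T$ lies in at least $k$ triangles of $\T$;
\item[(R2)] $\Pr(p=x,\,q=y)\le M\mu(x)\mu(y)$ for all $x,y$;
\item[(R3)] for every set $W$ of vertices, $\Pr(\one_W(p)\ne\one_W(q))\ge\frac16\min\{\mu(W),1-\mu(W)\}$.
\end{itemize}

\begin{lemma}\label{lem:reg}
Consider at least $n^2k/M$ triangles on $n$ points, with no edge in more than $k$ of them, and put $M'=12(3M)^4$. They contain a $(k/M',M')$-regular family $\T$ with $|\T|\ge n^2k/M'$, in which every vertex $x$ has $\mu(x)\ge1/(6n)$.
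\end{lemma}
\noindent{\bf Proof.}
For a subfamily with $n'$ vertices and $E'$ edges, put $\tau=n'/n+E'/n^2\le2$. Choose a nonempty $\T$ that maximizes $|\T|/\tau^{3/2}$. Then $\tau^{3/2}n^2k/(3M)\le|\T|\le k(\tau n)^2$. Hence $\tau^{1/2}\ge1/(3M)$ and $|\T|\ge n^2k/(3M)^4$.

Deleting an edge or a vertex does not increase the ratio. So every edge lies in at least $|\T|/(2n^2)$ triangles, and every vertex in at least $|\T|/(2n)$. This gives (R1) and $\mu(x)\ge1/(6n)$. It also gives (R2), since each edge has probability at most $k/(3|\T|)$.

Let $\alpha$ and $\beta$ be the fractions of the triangles that lie inside $W$ and inside its complement, say with $\alpha\le\beta$. Maximality gives $\alpha^{2/3}+\beta^{2/3}\le1$, and so $\sqrt2\alpha+\beta\le1$. The remaining fraction $\partial=1-\alpha-\beta$ therefore satisfies $\mu(W)\le\alpha+\partial\le4\partial$. The probability in (R3) equals $2\partial/3$. \qed

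\medskip
We next attach heights to a family $\T$; see~\cite{BG} for background. For a place $v$ of $F$, let $\C_v$ be the completed algebraic closure of $F_v$, with the absolute value that extends the usual one on $\Q_v$. \emph{All sums over $v$ carry the weights $[F_v:\Q_v]/[F:\Q]$.} Thus the infinite places have total weight $1$, and the product formula reads $\sum_v\log|\lambda|_v=0$ for $\lambda\in F^\times$.

A \emph{norm} at $v$ is a function $\|x\|=\|gx\|_0$ with $g\in SL_3(\C_v)$, where $\|\cdot\|_0$ is the Hermitian norm if $v$ is infinite and the maximum norm if $v$ is finite. Covectors receive the dual norm. The norm is \emph{admissible} if $\|\omega\|\le1$ for finite $v$, or $\|\omega\|\le c_0$ for infinite $v$. Here $c_0<1$ is an absolute constant, small enough for Lemma~\ref{lem:match} below.

By \eqref{eq:ell} we have $\det(\ell_p,\ell_q,\ell_r)=-2$, so $\E\log\|\ell_p\|\ge\frac13\log|2|_v$ for every norm. At each place we choose an admissible norm that minimizes $\E\log\|\ell_p\|$ to within $\eta_v$. At infinite places we take $\eta_v=1$. At almost all finite places the norm $\|\cdot\|_0$ is an exact minimizer, and we take it, with $\eta_v=0$. At the remaining places we take $\eta_v>0$ so small that $\sum_{v\text{ finite}}\eta_v\le\theta$, where $\theta$ is a small parameter. Put
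$$
a_v(x)=\log\frac{\|x\|}{|\omega(x)|},\qquad
d_v(x,y)=\frac{\|x\times y\|}{\|x\|\,\|y\|},\qquad
\tilde d_v(x,y)=\frac{\|\ell(x,y)\|}{\|x\|\,\|y\|},
$$
and $s_v=-\log d_v$, $\sigma_v=-\log\tilde d_v$. Then $a_v\ge0$, $s_v\ge0$ and $\sigma_v\ge-\eta_v$. Finally, let
$$
H_v=\E\,a_v(p),\qquad A_v=\E\,\sigma_v(p,q),\qquad H=\sum_vH_v,\qquad A=\sum_vA_v .
$$
The theorem follows from two opposite estimates on the mean height $H$.

\begin{prop}\label{prop:lower}
There are absolute constants $j\ge1$ and $\theta_0>0$ such that, if $\theta\le\theta_0$ and $\T$ is $(\theta^{-2j-2},\theta^{-1})$-regular, then $A\ge0$ and $H\ge(A+1)/(j\theta)$.
\end{prop}

Let $\T$ be the family that Lemma~\ref{lem:reg} extracts from the triangles in \eqref{eq:tight}. It is $(n^{1/6}/K,K)$-regular and has at least $n^{13/6}/K$ members. For small $\delta$, Proposition~\ref{prop:lower} applies to it with $\theta=n^{-1/(20j+20)}$.

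\begin{prop}\label{prop:upper}
If $\delta$ is small enough, this family satisfies $H\le K(A+1)$.
\end{prop}

Together the two propositions give $n^{1/(20j+20)}\le n^{O(\delta)}$. This is false when $\delta$ is a sufficiently small absolute constant, and the theorem follows. \qed

\subsection{Proof of Proposition~\ref{prop:count}}

Define a bipartite graph on two copies of $\R^4$, by joining $(q,q')$ to $(r,r')$ when $\ell(q,r)$ and $\ell(q',r')$ are the same line of $\R^2$ and the four points are not collinear. Each neighborhood $N(\cdot)$ is a semialgebraic set of bounded complexity and dimension at most two. Raz and Sharir~\cite[Proposition~7]{RS} show that two distinct vertices on the same side have at most three common neighbors.

We need an incidence bound for this graph on arbitrary finite sets. We derive it by the method of Solymosi and Tao~\cite{SoT}, from the following two facts. For a finite $X\subset\R^d$ and $D\ge1$, there is a nonzero polynomial of degree $O(D)$ each of whose \emph{cells} (the components of the complement of its zero set) contains at most $|X|/D^d$ points of $X$~\cite{GK}. A variety of dimension $i$ and bounded degree meets $O(D^i)$ of these cells~\cite{BB}.

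\begin{lemma}\label{lem:R4}
Finite sets $X$ and $Y$ on opposite sides span $O_\eps(|X|^{2/3+\eps}|Y|^{2/3}+|X|+|Y|)$ edges of this graph.
\end{lemma}
\noindent{\bf Proof.}
Suppose first that each $N(y)$ is replaced by a subset of bounded complexity and dimension at most one. Project generically to a plane, and cut each subset into $O(1)$ simple arcs and points. Two arcs meet $O(1)$ times, and two points of $X$ lie on $O(1)$ common arcs. By Sz\'ekely's bound~\cite[Theorem~8]{Sz}, there are $O(|X|^{2/3}|Y|^{2/3}+|X|+|Y|)$ incidences. The same holds with $X$ and $Y$ exchanged.

In general we use induction on $|X|$. By the bound on common neighbors, we may assume that $|X|^{1/2}\le|Y|\le|X|^2$, so that $|X|$ and $|Y|$ are at most $|X|^{2/3}|Y|^{2/3}$. Partition $X$ with a large constant $D$. Each $N(y)$ meets $O(D^2)$ of the $O(D^4)$ cells. By H\"older's inequality, the inductive bounds in the cells add up to the inductive constant times
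$$
O(D^{-4\eps})|X|^{2/3+\eps}|Y|^{2/3}+|X|+O(D^2|Y|).
$$
This is less than half of the asserted bound once $D$, and then $|X|$, are large.

Let $G$ be the zero set, and put $Y^*=\{y\in\R^4:\dim(N(y)\cap G)=2\}$. The edges between $X\cap G$ and $Y\setminus Y^*$ are covered by the first paragraph. So are those between $X$ and $Y\cap Y^*$, because $\dim(N(x)\cap Y^*)\le1$ for every $x$. Indeed, otherwise the pairs $(y,x')$ with $y\in N(x)\cap Y^*$ and $x'\in N(y)\cap G\setminus\{x\}$ would form a four-dimensional set with a finite-to-one map into $G$. \qed

\medskip
Theorem~\ref{ST} gives $E=O(n^2/m)$. This proves the proposition if $w\le Cm$, where $C$ is a large constant. Otherwise put $D=\lfloor(w/(Cm))^{1/2}\rfloor$, and note that $D^2\le w\le n$.

Partition $S$ by a square-free polynomial of degree $O(D)$. From its zero set, mark and remove the singular points, and $O(D^2)$ further points, so that each of the $O(D^2)$ remaining arcs contains at most $n/D^2$ points of $S$. Call the cells, the arcs and the marked points \emph{parts}. The set $\Pi$ of ordered pairs of points of $S$ that lie in a common part has size $O(n^2/D^2)=O(n^2m/w)$.

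Fix a line $\lambda$ of the class. The condition $\ell(q,r)=\lambda$ defines a homeomorphism $q\mapsto r$ of $\R^2\setminus\lambda$, which is $(x_1,x_2)\mapsto(x_1-1/x_2,x_2)$ in suitable coordinates. The zero set, its preimage under this map, and $\lambda$ together form a curve of degree $O(D)$. This curve, its singular points, the marked points and their preimages divide the plane into $O(D^2)$ connected pieces. On each piece outside $\lambda$, the part of $q$ and the part of $r$ are both fixed.

By the Cauchy--Schwarz inequality, there are $\Omega(w^2/D^2)=\Omega(Cwm)$ ordered pairs of edges $(q,r),(q',r')$ of $\lambda$ with $(q,q'),(r,r')\in\Pi$. At most $4wm$ of them have $q'$ on the line through $q$ and $r$. Summing over the $\Omega(E/w)$ lines, and applying Lemma~\ref{lem:R4} with $X=Y=\Pi$, we get
$$
Em=O\big(n^{\eps}(n^2m/w)^{4/3}\big).
$$
Hence $E^3w^4=O(n^{8+3\eps}m)=O(n^{10+3\eps}/E)$, as required. \qed

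\subsection{Proof of Proposition~\ref{prop:lower}}\label{sec:lower}

We choose $j$ at the end, and assume that $\theta\le1/j$ is small. Unless stated otherwise, all constants in this subsection are absolute, and in particular independent of $j$, $\theta$ and $F$. We write $\|\cdot\|_2$ for the $L^2$ norm of a random variable. By Cheeger's inequality~\cite{SJ} for the first estimate, and by integration over level sets for the second, (R3) implies that every real function $f$ on the vertices satisfies
\begin{equation}\label{eq:poinc}
\Var f(p)=O\big(\|f(p)-f(q)\|_2^2\big),\qquad \E|f(p)-\E f(p)|=O\big(\E|f(p)-f(q)|\big).
\end{equation}

\paragraph{Two apexes with common witnesses.}
We use a form of dependent random choice. Draw $(p,q,r)$, and write $\ell=\ell_p$. Given $p$, draw $j$ further independent triangles $(p,q_i,r_i)$ from the same conditional law. The $i$th \emph{witness} $x_i$ is $q_i$ with probability $1-\theta$, in which case we call it \emph{genuine}. Otherwise it is an independent sample from $\mu$.

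Let $\F$ be the information $(q,r,x_1,\dots,x_j)$. Run the whole experiment a second time, conditionally independently given $\F$, and mark the second run by primes. Thus $p$ and $p'$ are two apexes over $(q,r)$, and both lie on $\ell$.

By (R2), $\Pr(x_i=y\mid p)/\mu(y)$ lies between $\theta$ and $\theta^{-1}$. By (R1) and Bayes' rule, every value of $p$ has probability at most $\theta^2$ given $\F$. Hence every event $\cE$ of the first run satisfies
\begin{equation}\label{eq:diag}
\|\Pr(\cE\mid\F)\|_2^2=\Pr(\cE\cap\cE')\le\Pr(\cE\cap\cE',\ p\ne p')+\theta^2\Pr(\cE).
\end{equation}
Put
$$
\Gamma_v=\E[s_v(p,p');\,p\ne p'],\qquad Z_v=A_v+\Gamma_v+2\eta_v,\qquad \Err_v=j^{-1/2}Z_v+\theta H_v,
$$
and $\Gamma=\sum_v\Gamma_v$, $Z=\sum_vZ_v$. Each of $\Gamma_v$, $\eta_v$ and $\E|\sigma_v(p,q)|$ is at most $Z_v$.

\paragraph{The product formula.}
For a nonzero vector or covector $x$ over $F$, put $h(x)=\sum_v\log\|x\|_v$. This is invariant under scaling. For a point $x$ on a line $\lambda$, put $u(x,\lambda)=h(x)-h(\lambda)/2$. If $x\ne y$ lie on $\lambda$, then $x\times y$ is a nonzero multiple of $\lambda$, so
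\begin{equation}\label{eq:product}
\sum_vs_v(x,y)=u(x,\lambda)+u(y,\lambda).
\end{equation}
Write $u=u(p,\ell)$. Since $p,q,r$ have the same law,
\begin{equation}\label{eq:A}
A=\E[h(q)+h(r)-h(\ell)]=2\E u .
\end{equation}
The left side of \eqref{eq:product} is nonnegative. So at most one point of $\ell$ has a negative value of $u$, and its absolute value is at most the value at any other point. That point has probability at most $\theta^2$ given $\F$, and therefore $\E u^-\le2\theta^2\E u^+$. It follows that
\begin{equation}\label{eq:global}
0\le\E|u|\le A,\qquad \Gamma\le(1+\theta)A,\qquad A+1\le Z\le3(A+1).
\end{equation}
Our aim is to show, place by place, that $\Gamma$ is noticeably larger than $A$.

\paragraph{Geometry at one place.}
Fix $v$, and omit it from $a,d,\tilde d,s,\sigma,\eta$. The function $d$ is the chordal metric of the projective plane over $\C_v$, and we use the same formula for the distance between two lines. For a point and a line, put $d(x,\xi)=|\xi(x)|/(\|\xi\|\,\|x\|)$. In all cases $s=-\log d$. We need three facts.

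First, for points $x,y$ and lines $\xi,\xi'$,
\begin{equation}\label{eq:sines}
s(x,y)+s(\xi,\xi')\ge\min\{s(x,\xi),s(y,\xi),s(x,\xi'),s(y,\xi')\}-O(\eta).
\end{equation}
To see this, use $(x\times y)\times\xi=\xi(x)y-\xi(y)x$ to bound $d(x,y)\,d(x\times y,\xi)$. Do the same for $\xi'$, and apply the triangle inequality.

Second, if $p'=p+z(r-q)$, then \eqref{eq:ell} gives $p\times p'=z\ell_p$, $\ell_q\times\ell'_q=\pm zq$ and $\ell_r\times\ell'_r=\pm zr$. Since $\log\|\ell(x,y)\|\le a(x)+a(y)+\eta$ for vertices $x,y$, we obtain
\begin{equation}\label{eq:move}
s(p,p')\ge s(\ell_q,\ell_q')-3a(r)-O(\eta),\qquad s(p,p')\ge s(\ell_r,\ell_r')-3a(q)-O(\eta).
\end{equation}
Third, $\ell_q(p)=-1$ gives
\begin{equation}\label{eq:dist}
s(p,\ell_q)=2a(p)+a(r)-\sigma(r,p).
\end{equation}

The choice of the norm enters through the following lemma.

\begin{lemma}\label{lem:balance}
Let $t_v=C\eta$, for a large absolute constant $C$. If $b$ is a projective point with $a(b)>t_v$ (possibly $\omega(b)=0$), then $\Pr(s(b,\ell)>t_v)\le0.9$.
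\end{lemma}
\noindent{\bf Proof.}
Choose $t>t_v$, with $e^t\in|\C_v^\times|$, that is smaller than $a(b)$ and than every value of $s(b,\ell)$ exceeding $t_v$. Extend $b$ to an orthogonal basis. Multiply the norm by $e^{-2t/3}$ along $b$, and by $e^{t/3}$ along the other two basis vectors. The new norm of $\omega$ is at most $e^{-t/3+O(\eta)}$, so the new norm is admissible. If $s(b,\ell)>t_v$, then $\log\|\ell\|$ drops by at least $t/3-O(\eta)$. In any case it grows by at most $2t/3$. If the probability exceeded $0.9$, the mean would drop by more than $\eta$. \qed

\medskip
We measure balls of radius $e^{-t}$, in the projective plane or its dual, by $dt$ times the following \emph{weight}. At a finite place we count closed balls. At an infinite place we embed the plane isometrically in the space $\R^9$ of Hermitian matrices, by sending a unit vector $x$ to $xx^*/\sqrt2$. We then use Euclidean balls, with Lebesgue measure on the centers divided by the volume of a ball. At every scale $t$, the balls through a given point have weight $1$.

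A ball containing $x$ and $y$ has $t\le s(x,y)+O(\eta)$. The balls with $t<s(x,y)$ that contain $x$ and not $y$ have total measure $O(\eta)$.

\paragraph{Concentration of lines.}
For a ball $\cL$ of lines, of scale $t>2t_v$, put
$$
f(x)=\Pr(\ell\in\cL\mid p=x),\qquad g=f\,\one[f>\theta].
$$
Let $V=\int\|g(p)\|_2^2\,d\cL$, the integral being over all such balls. This measures how strongly the lines through a vertex cluster. The next lemma says that such clustering forces apexes to be close.

\begin{lemma}\label{lem:V}
$V=O(Z_v)$.
\end{lemma}
\noindent{\bf Proof.}
Fix $\cL$, and write $\|g\|_2$ for $\|g(p)\|_2$. Any line of $\cL$ contains a point $b$ with $\omega(b)=0$, and every line $\xi$ of $\cL$ then has $s(b,\xi)>t_v$. So $\E g\le0.9$, by Lemma~\ref{lem:balance}. Let $\chi$ be the indicator of the event that $\ell_q\in\cL$ and $f(q)>\theta$, so that $\E[\chi\mid q]=g(q)$. The quantity $\E[\chi g(q)g(p)]$ is at most each of
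$$
\E[g(q)g(p)]\le\|g\|_2^2-\Omega(\Var g)\qquad\text{and}\qquad0.9\|g\|_2^2+\|g\|_2(\Var g)^{1/2},
$$
where we used \eqref{eq:poinc}. It is therefore at most $(1-\Omega(1))\|g\|_2^2$. As $f\le g+\theta$, we get $\E[\chi g(q)(1-f(p))]=\Omega(\|g\|_2^2)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:escape}
\|g\|_2=O\big(\|\E[\chi(1-f(p))\mid q]\|_2\big).
\end{equation}
Put $\chi_0=\chi\,\one[t\le3\min\{a(p),a(r)\}]$. Then
$$
\chi(1-f(p))\le\chi\,\one[t>3a(r)]+\chi\,\one[t>3a(p)]+\chi_0(1-f(p)).
$$
We bound the contribution of the $i$th term to \eqref{eq:escape} by $O(\|\Pr(\cE_i\mid\F)\|_2)$, for an event $\cE_i$ with $\Pr(\cE_i)\le\E g\le\|g\|_2^2/\theta$. The last term of \eqref{eq:diag} can then be absorbed, and we get
$$
\|g\|_2^2=O\Big(\sum_i\Pr(\cE_i\cap\cE_i',\ p\ne p')\Big).
$$

For the first term, let $\cE_1$ be the event that $\chi=1$ and $t>3a(r)$. This event serves, because $q$ is determined by $\F$. If it holds in both runs, then $\ell_q,\ell'_q\in\cL$, and \eqref{eq:move} confines $t$ to an interval of length $s(p,p')+O(\eta)$. So the integral over $\cL$ of this probability is $O(Z_v)$. The second term is treated in the same way, after a cyclic change of labels, using the second inequality in \eqref{eq:move}.

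For the third term, put $\phi(q)=\E[\chi_0(1-f(p))\mid q]$. Let $\cE_3$ be the event that $x_1$ is genuine, the triangle $(p,q_1,r_1)$ has $\chi_0=1$, and $\ell\notin\cL$. Then $\E[\one_{\cE_3}\phi(x_1)]=(1-\theta)\|\phi\|_2^2$. Since $x_1$ has law $\mu$ and is determined by $\F$, this gives $\|\phi\|_2\le2\|\Pr(\cE_3\mid\F)\|_2$.

Suppose that $\cE_3$ holds in both runs, and let $\xi=\ell(r_1,p)$ and $\xi'=\ell(r_1',p')$. Both lines belong to $\cL$. By \eqref{eq:dist}, $s(p,\xi)\ge t-\sigma(r_1,p)$, and likewise with primes. Now \eqref{eq:sines}, for the points $p,p'$ and the lines $\ell,\xi$, yields
$$
t\le s(\ell,\xi)+s(p,p')+|\sigma(r_1,p)|+|\sigma(r_1',p')|+O(\eta).
$$
The ball $\cL$ contains $\xi$ and not $\ell$, so the scales $t<s(\ell,\xi)$ contribute only $O(\eta)$. The integral is again $O(Z_v)$. \qed

\begin{lemma}\label{lem:tube}
If $\xi$ is any line and $\mu\{x:s(x,\xi)\ge D\}\ge\beta\ge8\theta$, then $D\le O(Z_v/\beta^2)$.
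\end{lemma}
\noindent{\bf Proof.}
Suppose that the event ``$s(p,\xi)\ge D$ and $s(\ell,\xi)<D/2$'' has probability at least $\beta/2$. By \eqref{eq:diag}, with probability at least $\beta^2/8$ it holds in both runs and $p\ne p'$. In that case $s(p,p')\ge D/2-O(\eta)$, by \eqref{eq:sines}, and the claim follows.

Otherwise $\Pr(s(\ell,\xi)\ge D/2)\ge\beta/2$. For each $t$ between $2t_v$ and $D/2-O(\eta)$, the balls that contain all these lines have weight at least $1/2$, and they satisfy $\E g\ge\beta/4$. So $\beta^2(D-O(\eta))\le O(V)$, and Lemma~\ref{lem:V} applies. \qed

\paragraph{Comparing edges with pairs of apexes.}
A \emph{test family} is a measure space of pairs $(B,B')$ of sets of vertices. We associate with it the quantities
$$
\kappa(x,y)=\int\one_B(x)\one_{B'}(y),\qquad
\Delta=\int\big(\mu(B)+\mu(B')\big),\qquad
N=\int\Pr(\ell\cap B\ne\emptyset,\ q_1\in B'),
$$
and assume that $\Delta$ is finite.

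\begin{lemma}\label{lem:key}
Suppose that $\int\one_B(x)\one_B(y)$ and $\int\one_{B'}(x)\one_{B'}(y)$ are at most $M(x,y)$ for all $x\ne y$. Then
$$
\E\,\kappa(p,q)\le(\rho+j^{-1/2})\,\E[M(p,p');\,p\ne p']+j^{-1/2}N+O(\theta\Delta)
$$
with $\rho=1$. If all the sets $B,B'$ lie in one set $W$ with $\Pr(\ell\cap W\ne\emptyset)\le0.9$, then this holds with an absolute constant $\rho=\rho_0<1$.
\end{lemma}
\noindent{\bf Proof.}
Put $X_B=\Pr(p\in B\mid\F)$ and $\Psi=\max\{\int X_B^2,\int X_{B'}^2\}^{1/2}$. As in \eqref{eq:diag},
$$
\|\Psi\|_2^2\le\E[M(p,p');\,p\ne p']+\theta^2\Delta .
$$
Fix $(B,B')$, and let $\pi(x)=\Pr(q\in B'\mid p=x)$. The fraction $\hat\pi$ of the witnesses that lie in $B'$ is determined by $\F$. Given $(p,q,r)$, it has mean $\pi_1(p)=(1-\theta)\pi(p)+\theta\mu(B')$ and variance at most $\pi_1(p)/j$. Also, $X_B=0$ unless $\ell$ meets $B$. Therefore
\begin{align*}
(1-\theta)\Pr(p\in B,\,q\in B')&\le\E[\one_B(p)\hat\pi]=\E[X_B\hat\pi]\\
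&\le\E[X_B\pi_1(p)]+j^{-1/2}\big(\E X_B^2+\E[\pi_1(p);\,\ell\cap B\ne\emptyset]\big).
\end{align*}
Integrating over the family gives
$$
\E\,\kappa(p,q)\le\int\E[X_B\pi(p)]+j^{-1/2}(\|\Psi\|_2^2+N)+O(\theta\Delta).
$$
Put $\varphi(r)=\E[\Psi\mid r]$. Since $(r,p)$ has the law of $(p,q)$, we have $\pi(r)=\E[X_{B'}\mid r]$. So $(\int\pi^2)^{1/2}\le\varphi$ pointwise, by Minkowski's inequality. Hence the integral above is at most
$$
\E[\Psi\varphi(p)]=\|\Psi\|_2^2-\tfrac12\|\Psi-\varphi(r)\|_2^2-\tfrac12\|\Psi-\varphi(p)\|_2^2 .
$$
This proves the first assertion. The sum of the two subtracted terms is $\Omega(\|\varphi(r)-\varphi(p)\|_2^2)$. By \eqref{eq:poinc} it is $\Omega(\Var\varphi)$, and so it is also $\Omega(\Var\Psi)$. Under the extra hypothesis, $\Psi$ vanishes with probability at least $0.1$, and then $\Var\Psi\ge0.1\|\Psi\|_2^2$. \qed

\medskip
Call a test family \emph{$L$-graded} if its measure is $dt$ times a weight, over scales $t\ge-L$, and the following conditions hold. At each scale, a given vertex lies in $B$ with weight at most $1$, and likewise in $B'$. Every $x\in B\cup B'$ has $t\le3a(x)+L$. Every $x\in B$ and $y\in B'$ have $t\le\sigma(x,y)+L$.

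\begin{lemma}\label{lem:N}
An $L$-graded family has $\Delta=O(H_v+L)$ and $N=O(Z_v+\theta H_v+L)$.
\end{lemma}
\noindent{\bf Proof.}
The first bound is immediate. Suppose that $b\in\ell\cap B$ and $q_1\in B'$, and let $\ell_1=\ell(q_1,r_1)$, a line through $p$. Since $\ell_1(b)$ equals the value of $\ell(b,q_1)$ at $r_1$, we have $s(b,\ell_1)\ge\sigma(b,q_1)-\sigma(q_1,r_1)$. By \eqref{eq:sines}, $s(p,b)+s(\ell,\ell_1)\ge s(b,\ell_1)-O(\eta)$. By bilinearity, $\sigma(p,q_1)\ge\min\{\sigma(b,q_1),s(p,b)\}-O(\eta)$. These inequalities and the grading give
$$
t\le|\sigma(p,q_1)|+|\sigma(q_1,r_1)|+\min\{s(\ell,\ell_1),3a(q_1)\}+L+O(\eta).
$$
The minimum is at most $O(\eta)$ plus the measure of the balls $\cL$ with $2t_v<t\le3a(q_1)$ that contain both $\ell$ and $\ell_1$. Given $(p,q_1,r_1)$, the line $\ell$ lies in $\cL$ with probability $f(p)\le g(p)+\theta$. So the mean of this measure is at most $V+3\theta H_v$, and Lemma~\ref{lem:V} completes the proof. \qed

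\medskip
To build test families, we show that $\tilde d$ behaves like a distance.

\begin{lemma}\label{lem:match}
The following hold for every admissible norm.
\begin{itemize}
\item[(i)] $\sigma(x,y)\le3\min\{a(x),a(y)\}$, up to an additive $O(1)$ if $v$ is infinite.
\item[(ii)] If $v$ is finite and $t>0$, then $\{x:\sigma(x,y)\ge t\}$ is empty or a ball of radius $e^{-t}$. The same holds with the roles of $x$ and $y$ exchanged.
\item[(iii)] If $v$ is infinite, there is a map $\psi$ of the projective plane such that, with $\gamma=1-O(\|\omega\|^3)$,
$$
d(\psi y,\psi y')\ge\gamma\,d(y,y'),\qquad \gamma\,d(x,\psi y)\le\tilde d(x,y)\le2d(x,\psi y)+e^{-a(x)-2a(y)} .
$$
\end{itemize}
\end{lemma}
\noindent{\bf Proof.}
Let $\|y\|=1$. The linear map $x\mapsto\ell(x,y)$ has determinant $\pm\omega(y)^3$. Its norm is at most $1$ if $v$ is finite, and at most $2$ otherwise. This and the symmetric statement give (i).

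If the set in (ii) is nonempty, then $|\omega(y)|<1$ by (i). So the map reduces to $x\mapsto x\times y$ modulo the maximal ideal, and two of its elementary divisors are units. This proves (ii).

For (iii), restrict the covector $\ell(x,y)$ to $y^\perp$. The resulting linear map of $x$ differs from the restriction of $x\times y$ by $O(\|\omega\|^3)$, as do its first derivatives in $y$. For small $c_0$ it therefore has rank two, with singular values $1+O(\|\omega\|^3)$. Its kernel $\psi y$ defines a map within $O(\|\omega\|^3)$ of the identity in the $C^1$ norm. The remaining component of $\ell(x,y)$ is its value at $y$, which is $-\omega(x)\omega(y)^2$. \qed

\begin{lemma}\label{lem:local}
There is an absolute constant $\rho_1<1$ such that $A_v\le\rho_1\Gamma_v+O(\eta_v+\Err_v)$ at every place.
\end{lemma}
\noindent{\bf Proof.}
Let $v$ be finite. At each scale $t>3t_v$, take all pairs $(B,B')$ of balls of radius $e^{-t}$ with $\sigma\ge t$ on $B\times B'$. By bilinearity, this condition holds as soon as it holds at one pair of points. By Lemma~\ref{lem:match} the family is $0$-graded. We have $\kappa\ge\sigma-3t_v$, and we can take $M=s$.

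For $x\in B$ and $y\in B'$ we have $a(x),a(y)\ge t/3$, and hence $s(x,y)\ge2t/3$. So each pair lies in a single class $W$ of the equivalence relation $s(x,y)>t_v$, and that class contains a point $b$ with $a(b)>t_v$. By Lemma~\ref{lem:balance}, $\ell$ meets $W$ with probability at most $0.9$. Apply Lemma~\ref{lem:key} to the pairs in each class, with the majorant $\one_W(x)s(x,y)$. Summing over the classes and using Lemma~\ref{lem:N} gives the claim.

Now let $v$ be infinite, and let $I$ be a set of scales that is bounded from below. With each Euclidean ball $O$ of scale $t\in I$, associate the pair
\begin{equation}\label{eq:family}
B=\{x:x\in O,\ t\le3a(x)+C\},\qquad B'=\{y:\psi y\in O,\ t\le3a(y)+C\},
\end{equation}
where $C$ is a large constant. Let $\phi_0(z)$ be the fraction of a unit ball of $\R^9$ that is covered by its translate at distance $z$, and put $\Phi_I(z)=\int_I\phi_0(ze^t)\,dt$. This function is nonincreasing, and it is $1$-Lipschitz in $\log z$. By Lemma~\ref{lem:match}(i), the restrictions on $t$ in \eqref{eq:family} hold whenever $\tilde d(x,y)e^t\le2$. Lemma~\ref{lem:match}(iii) then shows that
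\begin{equation}\label{eq:kernels}
\kappa\ge\Phi_I(\tilde d)-O(\|\omega\|^3),\qquad\text{and we can take}\qquad M=\Phi_I(d)+O(\|\omega\|^3).
\end{equation}
It also shows that $t\le\sigma+O(1)$ on $B\times B'$.

Take $I=[t_1,\infty)$, for a large constant $t_1$. The family is $O(1)$-graded, and $\Phi_I(z)=\log(1/z)+O(1)$ for $z\le2$. Cut $\R^9$ by a randomly shifted grid into cubes $W$ of diameter $e^{-t_v}/2$, and consider the families $(B\cap W,B'\cap W)$. A cube whose family contains any vertex contains one with $a>t_v$. So Lemma~\ref{lem:key} applies to it with $\rho_0$ and the majorant $\one_W(x)M(x,y)$. The quantities $N$ and $\Delta$ of these families add up to at most those of the whole family.

Points $x\in B$ and $y\in B'$ are at distance $O(e^{-2t_1/3})$. For large $t_1$ they lie in the same cube with probability at least $\rho_0^{1/2}$. Summing over the cubes and averaging over the grid, we obtain $\rho_0^{1/2}A_v\le\rho_0\Gamma_v+O(1+\Err_v)$. \qed

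\medskip
Lemma~\ref{lem:local} loses an additive constant at the infinite places. When $A$ is bounded we cannot afford this loss, and we need a finer estimate.

\begin{lemma}\label{lem:arch}
For every $C_1$ there is $c_1>0$ such that, for every sufficiently large $R$ and every infinite place $v$,
$$
A_v\le\Gamma_v-c_1\one[Z_v\le C_1]+O(1/R)+O_R(\Err_v).
$$
The implied constants may depend on $C_1$.
\end{lemma}
\noindent{\bf Proof.}
Take orthonormal coordinates in which $\omega$ is a multiple of the third coordinate. Multiply the norm by $R^{-1/3}$ along the first two axes, and by $R^{2/3}$ along the third. We mark quantities computed in the new norm by a star. The cube of the new norm of $\omega$ is at most $R^{-2}$, so $|\tilde d^*-d^*|\le R^{-2}$.

The logarithm of each norm changes by $O(\log R)$. Since $p,p',q,r$ have the same law and $p\times p'$ is a multiple of $\ell$, these changes cancel in $A_v-\Gamma_v$, except on the event $p=p'$. Hence $A_v^*-\Gamma_v^*=A_v-\Gamma_v+O(\theta\log R)$.

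Let $I_0=[\log R+t_0,\,\log R+t_0+1]$, where $t_0$ will depend only on $C_1$, and let $I_1=[-\log R,\infty)\setminus I_0$. For $0<z\le2$ we have
\begin{equation}\label{eq:log}
\Phi_{I_0}(z)+\Phi_{I_1}(z)=\log(1/z)+b_R+O(1/R),
\end{equation}
where $b_R\ge0$ does not depend on $z$. The family \eqref{eq:family}, built from $I_1$ and the new norm, is $O_R(1)$-graded for the old norm. Lemmas~\ref{lem:key} and~\ref{lem:N}, together with \eqref{eq:kernels}, give
\begin{equation}\label{eq:I1}
\E\,\Phi_{I_1}(\tilde d^*(p,q))\le\E[\Phi_{I_1}(d^*(p,p'));\,p\ne p']+O(R^{-2})+O_R(\Err_v).
\end{equation}

On $I_0$ we have $\Phi_{I_0}(\tilde d^*)=\Phi_{I_0}(d^*)+O(1/R)$. Call a ball $O$ of the new metric \emph{good} if $\ell$ contains a vertex of $O$ with probability at most $0.9$. Apply Lemma~\ref{lem:key} to each single pair $(O,O)$, for which $N$ and $\Delta$ are at most $2\mu(O)$. By \eqref{eq:diag}, $\Pr(p,p'\in O,\ p\ne p')\ge\mu(O)^2-\theta^2\mu(O)$. Integrating over the balls with scale in $I_0$, we get
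\begin{equation}\label{eq:I0}
\E\,\Phi_{I_0}(\tilde d^*(p,q))\le\E[\Phi_{I_0}(d^*(p,p'));\,p\ne p']-(1-\rho_0)\int_{\text{good}}\mu(O)^2+O(R^{-1}+j^{-1/2}).
\end{equation}
By \eqref{eq:log}, \eqref{eq:I1} and \eqref{eq:I0}, it remains to bound the last integral from below, uniformly in $R$, when $Z_v\le C_1$.

By Lemma~\ref{lem:tube}, there is $\delta_0>0$, depending only on $C_1$, such that the $\delta_0$-neighborhood of every line, in the old metric, has mass at most $0.01$. So the vertices $x$ with $d(x,\omega)>\delta_0$ and $\Pr(d(x,\ell)\le\delta_0)\le0.9$ form a set $G$ of mass at least $0.97$.

In the affine chart $(x_1/x_3,x_2/x_3)$, the set $G$ lies within distance $1/\delta_0$ of the origin. Within distance $R$ of the origin, $d^*$ is comparable to $1/R$ times the Euclidean distance of the chart. Hence, if $t_0$ is large in terms of $\delta_0$, every ball with scale in $I_0$ that meets $G$ has old diameter at most $\delta_0$, and is therefore good. These balls have total measure $O((e^{t_0}/\delta_0)^9)$, and the integral of $\mu(O)$ over them is at least $0.97$. The Cauchy--Schwarz inequality gives the required lower bound. \qed

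\paragraph{Summing over the places.}
Suppose that $H<(A+1)/(j\theta)$. Then $\sum_v\Err_v=O(j^{-1/2}(A+1))$. Lemma~\ref{lem:local} and \eqref{eq:global} give
$$
A\le\rho_1(1+\theta)A+O(1)+O(j^{-1/2}A).
$$
So, for all large $j$, we have $Z\le C_1/2$ with an absolute constant $C_1$. The infinite places with $Z_v\le C_1$ then have weight at least $1/2$. We sum again, using Lemma~\ref{lem:local} at the finite places and Lemma~\ref{lem:arch} at the infinite ones:
$$
A\le(1+\theta)A-c_1/2+O(\theta+1/R)+O_R(j^{-1/2}).
$$
Since $A=O(1)$, this is false if we choose $R$, then $j$, and then $1/\theta_0$ large enough. This proves Proposition~\ref{prop:lower}. \qed

\subsection{Proof of Proposition~\ref{prop:upper}}

We keep the notation of Section~\ref{sec:lower}. By \eqref{eq:global}, it suffices to show that $H\le KZ$. The idea is that the collinear triples determine a large part of the configuration, through short chains of linear relations whose heights are under control.

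In every triangle we have $2h(p)-h(q)-h(r)=2u(p,\ell_p)-\sum_v\sigma_v(q,r)$. Subtracting the same identity for $q$ gives $\E|h(p)-h(q)|=O(Z)$. So $\E|h(p)-H|=O(Z)$, by \eqref{eq:poinc}. Call a point--line incidence $(x,\lambda)$ \emph{good} if
$$
|h(x)-H|\le CZ\qquad\text{and}\qquad|u(x,\lambda)|\le CZ .
$$
For a large constant $C$, the incidence $(p,\ell)$ is good with probability at least $1/2$. By \eqref{eq:tight}, each of its values has probability at most $Kn^{-5/3}$. So there are at least $n^{5/3}/K$ good incidences between at most $n$ points and $Kn^{3/2}$ lines. Repeatedly deleting points and lines of low degree leaves a nonempty set of good incidences in which every point has at least $n^{2/3}/K$ lines, and every line has at least $n^{1/6}/K$ points. We use only these incidences from now on.

A \emph{triple relation} in a set $Y$ of points is a nonzero vector $(\alpha_x)\in F^Y$ with $\sum\alpha_xx=0$, supported on three points incident to a common line. Let $\mathcal W\subset F^Y$ be the span of the triple relations.

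\begin{lemma}\label{lem:seeds}
There is a set $Y$ with $|Y|\ge n/K$ such that every vector of $\mathcal W$ with at most four nonzero entries is a combination of at most $K$ triple relations.
\end{lemma}
\noindent{\bf Proof.}
We grow $Y$ from a few \emph{seeds}, as in the spanning arguments for locally correctable codes~\cite{BDSS}. The \emph{cost} of a point is the number of triple relations needed to reduce its basis vector in $F^Y$ to a combination of those of the seeds. Start with a single seed. At each step, one of two cases applies.

Suppose that at least half of the incidences at $Y$ are on lines with just one point of $Y$. There are at least $|Y|n^{2/3}/K$ such lines, so some point $x\notin Y$ lies on at least $|Y|n^{-1/6}/K$ of them. Make $x$ a seed, and add all the points of these lines through $x$. This multiplies $|Y|$ by at least $1+1/K$, and increases the largest cost by at most $1$. There are at most $K$ steps of this kind.

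Otherwise, let $m\le|Y|^2$ be the number of lines with at least two points of $Y$. They have at least $|Y|n^{2/3}/K$ incidences with $Y$, so $m\ge|Y|^{1/2}n/K$ by Theorem~\ref{ST}. Add all their points. By Theorem~\ref{ST} again, the new set has size at least $|Y|^{1/4}n^{3/4}/K_0$, for a fixed $K_0=n^{O(\delta)}$. The largest cost is at most doubled and increased by $1$.

We stop when $|Y|\ge n/K_0^4$. Until then, each step of the second kind halves $\log(n/|Y|)$, so there are at most $\log_2\log n+O(1)$ such steps. At the end, the number of seeds and all the costs are at most $K$.

The reductions define a linear map $\pi$ from $F^Y$ to the span of the basis vectors of the seeds. The space $\pi(\mathcal W)$ is spanned by the images of at most $K$ triple relations $\beta_i$. Any $\alpha\in\mathcal W$ is therefore a combination of $\alpha-\pi\alpha$, the $\beta_i$, and the $\beta_i-\pi\beta_i$. If $\alpha$ has at most four nonzero entries, each of these vectors is a combination of at most $K$ triple relations. \qed

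\medskip
We now use the following theorem.

\begin{theorem}[{\bf Guth and Katz~\cite[Theorem~4.5]{GK}}]\label{GK}
Let $k\ge3$. Given $N$ lines in $\R^3$, with at most $B$ in any plane, there are $O(N^{3/2}/k^2+NB/k^3+N/k)$ points that lie on at least $k$ of them.
\end{theorem}

The set $Y$ has at least $n^{5/3}/K$ incidences. Prune them again, so that at least half remain and the degrees are still at least $n^{2/3}/K$ and $n^{1/6}/K$. By Theorem~\ref{ST}, at least $n/K$ points survive.

Lift each $x\in Y$ to the class of its basis vector in $(F^Y/\mathcal W)\otimes_F\R$. The lifts lie in the affine hyperplane where the coordinates sum to $1$, and they project back onto the original points. By the definition of $\mathcal W$, the points of each surviving line lift to a line. Project this configuration generically to $\R^3$. Theorem~\ref{GK} gives
$$
n\le K\big(n^{11/12}+Bn^{-1/2}+n^{5/6}\big).
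$$
So at least $n^{3/2}/K$ of the lifted lines lie in one plane. By Theorem~\ref{ST}, they contain the lifts of a set $Y'\subset Y$ of at least $n/K$ points.

Fix non-collinear points $y_1,y_2,y_3\in Y'$, and remove them from $Y'$. For each $x\in Y'$, the relation
$$
x=\alpha_1y_1+\alpha_2y_2+\alpha_3y_3
$$
then holds between the lifts as well. So its coefficient vector $\alpha$ lies in $\mathcal W$. By Lemma~\ref{lem:seeds}, $\alpha$ lies in the row space of a matrix whose rows are $m\le K$ independent triple relations.

For a nonzero $\beta\in F^Y$, put $h(\beta)=\sum_v\log\max_y|\beta_y|_v\|y\|_v$, which is invariant under scaling. A triple relation on points $y,y',y''$ of a line $\lambda$ can be scaled so that $y'\times y''=\beta_y\lambda$, and cyclically. Since the incidences are good,
$$
h(\beta)\le h(y)+h(y')+h(y'')-h(\lambda)=H+O(Z).
$$
Up to scaling, $\alpha$ is the only vector of the row space that is supported on $x,y_1,y_2,y_3$. So there are $m-1$ independent columns outside these four, and $\alpha$ is proportional to the vector of the $m\times m$ minors that contain them. Multiply the column of each $y$ by a scalar of absolute value $\|y\|_v$, expand the minors, and sum over $v$. This gives
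$$
h(\alpha)\le m(H+O(Z))-(m-1)(H-O(Z))+\log m!\le H+KZ .
$$
Since $h(x)=H+O(Z)$, the numbers $\zeta_v(x)=\max_i\log^+(|\alpha_i|_v\|y_i\|_v/\|x\|_v)$ satisfy $\sum_v\zeta_v(x)\le KZ$. So do their averages $\bar\zeta_v$ over $Y'$.

Finally, put $D_v=\sum_ia_v(y_i)-\log|\det(y_1,y_2,y_3)|_v$. By the product formula, $\sum_vD_v=3H+O(Z)$. Using the smallest singular value, or elementary divisor, we find a line $\xi_v$ with $s_v(y_i,\xi_v)\ge D_v/3$ for $i=1,2,3$. At least half of the points $x\in Y'$ have $\zeta_v(x)\le2\bar\zeta_v$, and for these
$$
s_v(x,\xi_v)\ge D_v/3-2\bar\zeta_v-O(\eta_v).
$$
By Lemma~\ref{lem:reg} they have mass at least $1/K\ge8\theta$. So Lemma~\ref{lem:tube} gives $D_v\le6\bar\zeta_v+KZ_v$. Summing over $v$, we get $H\le KZ$. This completes the proof of Proposition~\ref{prop:upper}, and with it the proof of Theorem~\ref{main1}. \qed

\section{Unit-area triangles spanned by points of moderate height}\label{sec:height}

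The exponent $13/6$ plays no role in Proposition~\ref{prop:lower}. If a bound on the height is given in advance, we can therefore treat any multiplicity $k$ of the sides, and save a power of $k$ over the trivial bound $O(n^2k)$.

\begin{theorem}\label{main2}
There is an absolute constant $c>0$ with the following property. Let $S$ be a set of $n$ points whose coordinates are real algebraic numbers of absolute logarithmic Weil height at most $k^c$. Then any family of unit-area triangles of $S$ in which no side is used more than $k$ times has $O(n^2k^{1-c})$ members.
\end{theorem}
\noindent{\bf Proof.}
Suppose that $k$ is large and that the family has at least $n^2k^{1-c}$ members. Put $\theta=k^{-1/(4j+4)}$. If $c$ is small, Lemma~\ref{lem:reg} gives a $(\theta^{-2j-2},\theta^{-1})$-regular subfamily. By Proposition~\ref{prop:lower}, $A\ge0$ and $H\ge(A+1)/(j\theta)$.

On the other hand, the standard norms are admissible, after a fixed rescaling of the axes at the infinite places. Our norms nearly minimize $\E\log\|\ell\|$ at each place, so $\E h(\ell)=O(k^c)$. By \eqref{eq:A}, $2H=A+O(k^c)$. The two estimates are incompatible when $c<1/(4j+4)$. \qed

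\medskip
\noindent\emph{Remark.} The bound does not depend on the degree of the coordinates. It shows, in particular, that such a set spans $O(n^2k^{1-c})$ unit-area triangles in all if no line contains more than $k/2$ of its points.

\section{Unit-area triangles spanned by rational points}\label{sec:rational}

For rational points, the divisor bound can take the place of the witnesses.

\begin{theorem}\label{main3}
Let $S$ be a set of $n$ points whose coordinates are fractions with numerators and denominators of absolute value at most $M$, where $M\ge3$. Then $S$ spans at most $n^2M^{O(1/\log\log M)}$ triangles of any given nonzero area.
\end{theorem}

For $M=n^{O(1)}$ this is $n^{2+o(1)}$. The lattice of Erd\H{o}s and Purdy shows that the exponent cannot be lowered.

\medskip
\noindent{\bf Proof.}
Scaling one coordinate reduces the problem to triangles with $\det(p,q,r)=1$, at the cost of replacing $M$ by $M^{O(1)}$. Use the standard norm at every prime, and a fixed admissible diagonal norm at the real place.

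The \emph{type} of an edge $(x,y)$ consists of the numbers $\sigma_v(x,y)$ for all primes $v$, together with $\lfloor\sigma_\infty(x,y)\rfloor$. By Lemma~\ref{lem:match}(i), the first part corresponds to a divisor of the cube of the common denominator of $y$, and the second takes $O(\log M)$ values. So the edges that end at a given $y$ have at most $D=M^{O(1/\log\log M)}$ types.

Let every point choose one of these types at random. Keep a triangle if each of its three edges has the type chosen by the point at which it ends. For some outcome, at least a $D^{-3}$ fraction of the triangles is kept. It suffices to show that only $O(n^2)$ triangles can be kept.

If more than $kn^2$ are kept, then deleting edges of low degree leaves a nonempty family in which every edge lies in at least $k$ triangles. Let $k\ge2$, and let $(p,q,r)$ be a random triangle of this family. Let $p'$ be the apex over $(q,r)$ that follows $p$ in the cyclic order along the real projective line $\ell(q,r)$. Then $(p',q,r)$ has the same law as $(p,q,r)$, so \eqref{eq:product} and \eqref{eq:A} give
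\begin{equation}\label{eq:rat}
\sum_v\E\,s_v(p,p')=\sum_v\E\,\sigma_v(p,q).
\end{equation}
All edges that end at $q$ have the same type. By Lemma~\ref{lem:match}(ii), $s_v(p,p')\ge\sigma_v(p,q)$ at every prime. By Lemma~\ref{lem:match}(iii), the apexes over $(q,r)$ form a set of diameter $O(\tilde d_\infty(p,q))$. The real projective line is a circle in the chordal metric, so the distances between consecutive apexes add up to $O(\tilde d_\infty(p,q))$ too. By Jensen's inequality,
$$
\E\,s_\infty(p,p')\ge\E\,\sigma_\infty(p,q)+\log k-O(1).
$$
Comparing with \eqref{eq:rat}, we get $k=O(1)$. \qed

\end{document}
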